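\documentclass[10pt,leqno]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,esint}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[proposition]{Definition}

\begin{document}
\title{\textbf{Rigidity of non-Hermitian symmetric Einstein metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
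Koiso showed that five families of irreducible compact symmetric spaces admit infinitesimal Einstein deformations. Four of them, $SU(n)$, $SU(n)/SO(n)$, $SU(2n)/Sp(n)$ and $E_6/F_4$, are not Hermitian, and each contains spaces with deformations that pass the second order obstruction. We compute the third order obstruction on these four families and show that it never vanishes. On the classical families the computation uses tensor products of sections that are parallel for different flat connections. It follows that every irreducible non-Hermitian symmetric space of compact type, in particular every compact simple Lie group, is isolated in the moduli space of Einstein metrics. The four families are also rigid as shrinking Ricci solitons.
\end{abstract}

\section{Introduction}

Let $(M^d,g)$ be a compact Einstein manifold with $\Rc=\Lambda g$ and $\Lambda>0$. We call $g$ \emph{rigid} if every Einstein metric sufficiently $C^\infty$-close to $g$ is isometric to a constant multiple of $g$. For $d\geq3$, the Einstein metrics with constant $\Lambda$ are the critical points of
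\begin{align}\label{S}
\cS(g')=\frac1{\Vol(g)}\int_M\big(R_{g'}-(d-2)\Lambda\big)\,dV_{g'}.
\end{align}
Modulo diffeomorphisms, the kernel of the second variation of $\cS$ at $g$ is the space of \emph{infinitesimal Einstein deformations}
\begin{align*}
\varepsilon(g)=\{h\in\Gamma(S^2M):\ \tr h=0,\ \divg h=0,\ \Delta_Lh=2\Lambda h\},
\end{align*}
where $\Delta_L$ is the Lichnerowicz Laplacian. If $\varepsilon(g)=0$, then $g$ is rigid. In 1980, Koiso \cite{Ko80} found that the only simply connected irreducible symmetric spaces of compact type with $\varepsilon(g)\neq0$ are
\begin{align}\label{list}
SU(n),\qquad SU(n)/SO(n),\qquad SU(2n)/Sp(n)\qquad(n\geq3),\qquad E_6/F_4,
\end{align}
and the complex Grassmannians $SU(p+q)/S(U(p)\times U(q))$ with $p,q\geq2$. This raised the problem of deciding whether these spaces are rigid.

Previous answers rest on the second order obstruction of \cite{Ko82}. Batat, Hall, Murphy and Waldron \cite{BHMW} proved that $SU(n)$ is rigid for odd $n$. Hall, Schwahn and Semmelmann \cite{HSS} related the spaces \eqref{list} to Jordan algebras, completed the second order analysis, and obtained the rigidity of $SU(n)/SO(n)$ for odd $n$. The Grassmannians with $p+q$ odd are rigid by \cite{NS,SS}. On the other hand, $SU(n)$ and $SU(n)/SO(n)$ for even $n$, and all the spaces $SU(2n)/Sp(n)$, have nonzero deformations that are integrable up to second order. On $E_6/F_4$ every deformation has this property. To our knowledge rigidity has remained open in all these cases. For $SU(n)$ it was known among left-invariant metrics \cite{DG}. We prove the following.

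\begin{theorem}\label{T1}
The symmetric metric on each space in \eqref{list} is rigid. Consequently, a compact manifold is rigid if its universal cover is an irreducible symmetric space of compact type other than a complex Grassmannian with $p,q\geq2$. In particular, the bi-invariant metric on every compact simple Lie group is rigid.
\end{theorem}

The complex Grassmannians are not treated in this work. Theorem \ref{T1} comes from a sign. If $g_s=g+sh+O(s^2)$ solves the Einstein equation up to $O(s^3)$, then $\cS(g_s)=\cS(g)+Q(h)s^4+O(s^5)$ for a number $Q(h)$ that depends only on $h$.

\begin{theorem}\label{T2}
Let $M$ be one of the spaces \eqref{list}. If $h\in\varepsilon(g)$ is nonzero and integrable up to second order, then $Q(h)>0$. Hence no nonzero element of $\varepsilon(g)$ is integrable up to third order.
\end{theorem}

The values of $Q$ are given in Theorems \ref{TA}, \ref{TB} and \ref{TE}. Third order obstructions were used before by Li and Zhang \cite{LZ}, for Ricci solitons near complex projective spaces.

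The difficulty in finding $Q$ is that one must first solve the second order equation, which means inverting $\Delta_L-2\Lambda$ on a tensor that is quadratic in $h$. Some of the tensors that arise resemble those in Lee's work on generalized Ricci solitons \cite{Lee}. He puts one Bismut connection on the first factor of $T^*M\otimes T^*M$ and the other on the second. On a Lie group, the product of a left-invariant and a right-invariant form is parallel for this \emph{mixed connection}, and he shows that such products are infinitesimal solitonic deformations. A symmetric space $G/K$ has two analogous flat connections on $G\times_K\mathfrak g$. In the classical cases we write $h$ in terms of a section $u$ that is parallel for one of them and a section $v$ that is parallel for the other. Every tensor in the second order equation is then a contraction of $u\otimes u$, $v\otimes v$ or the mixed tensor $u\otimes v$, and $\Delta_L$ acts on these contractions by a small explicit matrix. On $E_6/F_4$ the same reduction to linear algebra follows from the Cayley--Hamilton identity.

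We also obtain two consequences.

\begin{corollary}\label{C1}
On each space in \eqref{list}, every shrinking gradient Ricci soliton sufficiently close to $g$ is isometric to a constant multiple of $g$.
\end{corollary}

\begin{corollary}\label{C2}
On $E_6/F_4$ there are metrics arbitrarily close to $g$ with the same constant scalar curvature and strictly larger volume.
\end{corollary}

For the classical families, the instability in Corollary \ref{C2} is already visible in the third variation of $\cS$ (compare \cite{HSS}). On $E_6/F_4$ the third variation vanishes on $\varepsilon(g)$.

The paper is organized as follows. Section 2 describes the deformations and the two flat connections. Section 3 gives a rigidity criterion and a formula for $Q$. We evaluate this formula on the classical spaces in Section 4 and on $E_6/F_4$ in Section 5. The main results are proved in Section 6, and the variation formulas are derived in Appendix A.

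\section{Preliminary}

\subsection{Notations}
We identify symmetric 2-tensors, quadratic forms and self-adjoint endomorphisms. A function $\varphi$ also denotes the tensor $\varphi g$. We write $\fint$ for the mean value over $M$, and
\begin{align*}
(T,T')=\fint\langle T,T'\rangle,\qquad \widehat T=T-\tfrac12\tr T,\qquad \cL=\Delta_L-2\Lambda,\qquad \cE(g')=\Rc(g')-\Lambda g'.
\end{align*}
The first variation of $\cS$ is $-\widehat\cE$. For a symmetric 2-tensor $h$ we set $ge^h=g(e^h\cdot,\cdot)$ and
\begin{align}\label{ABW}
A_{ij}=\nabla_ih_{kl}\nabla_jh_{kl},\qquad B_{ij}=\nabla_lh_{ik}\nabla_lh_{jk},\qquad W_{ij}=h_{kl}\nabla_k\nabla_lh_{ij}.
\end{align}
We say that $h$ is a \emph{Killing tensor} if $\nabla_ih_{jk}+\nabla_jh_{ki}+\nabla_kh_{ij}=0$.

\subsection{Symmetric spaces and Jordan algebras}
Let $J$ be the Jordan algebra of Hermitian $n\times n$ matrices over $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$, with $n=3$ in the last case. Let $\beta=1,2,4,8$ be the dimension of the coefficient algebra. The product is $L_XY=X\circ Y=\frac12(XY+YX)$, and $\langle X,Y\rangle$ is the matrix trace of $X\circ Y$. The spaces $SU(n)/SO(n)$, $SU(n)$, $SU(2n)/Sp(n)$ and $E_6/F_4$ correspond to $\beta=1,2,4,8$. Write $M=G/K$, where $G=SU(n)\times SU(n)$ if $\beta=2$. The tangent space is the trace-free part $J_0$ of $J$, the group $K$ acts by automorphisms of $J$, and we normalize the metric by
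\begin{align*}
R(X,Y)=4[L_X,L_Y].
\end{align*}
See \cite{FK,HSS}. Let $\sigma_XY$ be the trace-free part of $X\circ Y$. Then $\langle\sigma_XY,Z\rangle$ is a parallel, totally symmetric, trace-free tensor.

We use two results of Koiso \cite{Ko80}. First, $\Delta_L$ acts on tensor fields as the Casimir operator of $G$. Second, $\dim\varepsilon(g)=\dim\mathfrak g$ for the spaces \eqref{list}. The description of $\varepsilon(g)$ in the next lemma is known \cite{GG,HSS}.

\begin{lemma}\label{Ljordan}
We have $\Lambda=\beta n$, and $\varepsilon(g)$ consists of the tensors $h=\sigma_b$, where $b$ is a Killing field. Each $h$ is a Killing tensor with $\nabla^*\nabla h=\Lambda h$. Put
\begin{align*}
p=|b|^2,\qquad D=\nabla b,\qquad E=D^*D,\qquad \cJ=R(\cdot,b)b,\qquad S=\sigma_{\sigma_bb}.
\end{align*}
Then, with $\kappa=\frac{\beta n}4+1-\frac\beta2-\frac2n$ and $\tau=\frac{\beta n}8+1-\frac\beta2-\frac3n$,
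\begin{align}\label{basic}
|h|^2=\kappa p,\quad \tr h^3=\tau\langle hb,b\rangle,\quad A=\kappa E,\quad B=\sum_l\sigma_{De_l}^2,\quad W=-\tfrac\Lambda2S,\quad \nabla^2p=2(E-\cJ).
\end{align}
\end{lemma}
\begin{proof}
At a point we may assume $b=\sum b_ic_i$, where the $c_i$ are the diagonal idempotents. Then $L_b$ equals $b_i$ on $c_i$, and it equals $\frac12(b_i+b_j)$ on the $\beta$-dimensional off-diagonal space $J_{ij}$. Since $\tr h^2=\tr L_b^2-\frac2np$ and $\tr h^3=\tr L_b^3-\frac3n\langle hb,b\rangle$, the first two formulas follow.

For a unit vector $e\in J_{ij}$ we have $R(b,e)e=(b_i-b_j)(c_i-c_j)$, and $R(b,e)=0$ for diagonal $e$. Summing gives $\Lambda=\beta n$. The Killing identity $\nabla^2_{X,Y}b=R(X,b)Y$ gives the formula for $\nabla^2p$, and also
\begin{align*}
h_{kl}\nabla_k\nabla_lb=-\tfrac\beta2\sum_{i<j}(b_i^2-b_j^2)(c_i-c_j)=-\tfrac\Lambda2\sigma_bb.
\end{align*}
As $\sigma$ is parallel, the formulas for $W$, $A$ and $B$ follow. For the same reason $h$ inherits the equations $\nabla^*\nabla b=\Lambda b$ and $\Delta_Lb=2\Lambda b$.

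The endomorphism $D$ lies in $\mathfrak k$, so it annihilates $\sigma$. This says that $h$ is a Killing tensor. A trace-free Killing tensor is divergence-free, so $h\in\varepsilon(g)$. Finally, $b\mapsto h$ is injective because $\kappa>0$, and it is onto by the dimension count.
\end{proof}

\subsection{Mixed connections}\label{mixed}
The bundle $G\times_K\mathfrak g$ contains $TM$ and has the two flat connections $\nabla^\pm_X=\nabla_X\pm\ad_X$, which the Cartan involution exchanges. Killing fields are the $TM$-components of parallel sections. As in \cite{Lee}, a tensor product of parallel sections is parallel for the mixed connection that uses the appropriate one of $\nabla^\pm$ on each factor. For the classical spaces this takes the following form. Every Killing field can be written as
\begin{align}\label{uv}
b=\tfrac12(u+v),\qquad \nabla_Xu=i[u,X],\qquad \nabla_Xv=-i[v,X],
\end{align}
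where $u$ and $v$ take values in trace-free Hermitian complex matrices. There are two cases.

\emph{Case A}: $M=SU(n)$. Here $u$ and $v$ are independent. They are the vector fields that are parallel for the two flat Bismut connections. Let $\Tr$ be the matrix trace and let $N=n$.

\emph{Case B}: $M=SU(m)/SO(m)$ with $m=n$ and $\nu=1$, or $M=SU(m)/Sp(n)$ with $m=2n$ and $\nu=-1$. Let $Y^\top$ be the adjoint of $Y$ for the $K$-invariant bilinear form on $\mathbb C^m$. Then $J$ consists of the Hermitian matrices with $X^\top=X$, and $v=u^\top$. Let $\Tr$ be $\nu$ times the complex matrix trace, and let $N=\Tr1=\nu m$. Thus $d=\frac12(N-1)(N+2)$.

In Section 4 we compute with the metric $\Tr(XY)$. For $\nu=-1$ this is $-2$ times the metric above. This is harmless: multiplying the metric by any constant $c\neq0$ preserves $\nabla$ and the endomorphism $h$, and divides $\Lambda$, $\cL$, $\cS$ and $Q$ by $c$. All our tensor identities remain valid, with $\kappa$ defined by $|h|^2=\kappa p$. The device is the familiar duality $N\leftrightarrow-N$ between orthogonal and symplectic groups \cite{Cv}.

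If $Y_a$ and $Y^a$ are dual bases of the full matrix algebra with respect to $\Tr$, then
\begin{align}\label{fierz0}
\sum\Tr(Y_aY)Y^a=Y,\qquad \sum Y_aYY^a=\Tr Y,\qquad \sum Y_aY(Y^a)^\top=Y^\top,
\end{align}
the last identity in Case B. Hence, for dual bases $e_l$ and $e^l$ of $J$,
\begin{align}\label{fierz}
\sum e_lYe^l=\gamma\Tr Y+\epsilon Y^\top,\qquad (\gamma,\epsilon)=(1,0)\text{ in Case A},\quad(\gamma,\epsilon)=(\tfrac12,\tfrac12)\text{ in Case B}.
\end{align}
In this normalization $\Lambda=2\gamma N$. Moreover $\kappa=\frac{n^2-4}{2n}$ in Case A and $\kappa=\frac{(N-2)(N+4)}{4N}$ in Case B.

\section{Integrability}

\subsection{A rigidity criterion}
Let $\cS''$ be the second variation at $g$. Its kernel is the sum of $\varepsilon(g)$ and the space of Lie derivatives of $g$ \cite[Chapter 12]{B}. For $h\in\varepsilon(g)$ we therefore have
\begin{align*}
\cS\big(g+sh+s^2k+O(s^3)\big)=\cS(g)+s^3\cS_3(h)+s^4Q_h(k)+O(s^5).
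\end{align*}
Here $Q_h$ is a polynomial in $k$ of degree two, with quadratic part $\frac12\cS''(k,k)$. Its critical points are exactly the tensors $k$ for which $\cE=O(s^3)$ along the curve.

\begin{defn}
We say that $h\in\varepsilon(g)$ is \emph{integrable up to order} $l$ if $\cE(g_s)=O(s^{l+1})$ for some curve $g_s=g+sh+O(s^2)$. If $h$ is integrable up to second order, $Q(h)$ denotes the unique critical value of $Q_h$.
\end{defn}

If $Q_h$ has a critical point, then it is invariant under translation by $\ker\cS''$. Its linear part on $\varepsilon(g)$ is $d\cS_3(h)$, so $h$ is then a critical point of $\cS_3$ on $\varepsilon(g)$.

\begin{proposition}\label{Pcrit}
Suppose that every nonzero critical point $h$ of $\cS_3$ on $\varepsilon(g)$ is integrable up to second order and satisfies $Q(h)\neq0$. Then $g$ is the only solution of $\cE=0$ in a neighborhood of $g$ in the slice $g+\ker\divg$. In particular, $g$ is rigid.
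\end{proposition}
\begin{proof}
We use the standard finite-dimensional reduction \cite{Ko83}. Let $\mathcal V=\ker\divg\cap\,\varepsilon(g)^\perp$, on which $\cS''$ is invertible in H\"older spaces. The analytic implicit function theorem gives a map $\Xi:\varepsilon(g)\to\mathcal V$, defined near $0$ with $\Xi(h)=O(|h|^2)$, such that $g+h+\Xi(h)$ is the unique nearby critical point of $\cS$ on $g+h+\mathcal V$. The function
\begin{align*}
\Phi(h)=\cS(g+h+\Xi(h))-\cS(g)=\cS_3(h)+\Phi_4(h)+O(|h|^5)
\end{align*}
is analytic, and its quartic term $\Phi_4(h)$ is the critical value of $Q_h|_{\mathcal V}$. Since $\mathcal V$ is a complement of $\ker\cS''$, we have $\Phi_4(h)=Q(h)$ whenever $h$ is integrable up to second order.

If the assertion fails, there are critical points $h_j\neq0$ of $\Phi$ with $h_j\to0$. By the \L ojasiewicz gradient inequality, $\Phi(h_j)=0$ for large $j$. Euler's identity then gives
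\begin{align*}
0=d\Phi(h_j)h_j-3\Phi(h_j)=\Phi_4(h_j)+O(|h_j|^5).
\end{align*}
Also $d\cS_3(h_j)=O(|h_j|^3)$. So a limit point $h$ of $h_j/|h_j|$ satisfies $d\cS_3(h)=0$ and $\Phi_4(h)=0$, which is a contradiction. Rigidity follows by rescaling and Ebin's slice theorem.
\end{proof}

\subsection{A formula for the obstruction}
For $h=\sigma_b$ define
\begin{align}\label{E2}
\cE_2=\tfrac14\cL(h^2)-\tfrac18\nabla^2|h|^2+W-\tfrac12A+B,\qquad \Theta=3\Lambda h^2-3A-6B+W.
\end{align}
By Lemma \ref{AL1}, $\cE(ge^{sh})=s^2\cE_2+O(s^3)$. The Bianchi identity gives $\divg\widehat\cE_2=0$. Since $\tr W=0$ and $\fint\tr A=\fint\tr B=\Lambda\fint|h|^2$, we also have
\begin{align}\label{const}
\fint\tr\cE_2=0,\qquad \fint\tr\Theta=-6\Lambda\fint|h|^2.
\end{align}

\begin{proposition}\label{PQ}
Suppose that $\cE_2$ is a finite sum of eigentensors of $\cL$ with nonzero eigenvalues. Then $h$ is integrable up to second order, and
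\begin{align}\label{Q}
Q(h)=\tfrac1{16}(h^2,\Theta)+(\widehat\cE_2,\cL^{-1}\cE_2).
\end{align}
\end{proposition}
\begin{proof}
The operator $T\mapsto\divg\widehat T$ intertwines $\Delta_L$ with the Hodge Laplacian. So it annihilates each eigencomponent of $\cE_2$, and hence also $k=-2\cL^{-1}\cE_2$. In this gauge the linearization of $\cE$ is $\cE'k=\frac12\cL k=-\cE_2$. Thus $g_s=ge^{sh+s^2k}$ satisfies $\cE(g_s)=O(s^3)$. By the first variation formula,
\begin{align*}
\cS(g_s)-\cS(ge^{sh})=-s^4(\widehat\cE_2,k)-\tfrac12s^4(\widehat{\cE'k},k)+O(s^5)=s^4(\widehat\cE_2,\cL^{-1}\cE_2)+O(s^5).
\end{align*}
The $s^4$ coefficient of $\cS(ge^{sh})$ is $\frac1{16}(h^2,\Theta)$ by Lemma \ref{AL2}.
\end{proof}

Distinct eigenspaces of $\cL$ are orthogonal and are preserved by $T\mapsto\widehat T$. We may therefore evaluate \eqref{Q} on one eigenspace at a time. By \eqref{const}, the constant multiples of $g$ contribute nothing to the second term, and they contribute
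\begin{align}\label{const2}
-\frac{6\Lambda}d\Big(\fint|h|^2\Big)^2
\end{align}
to $(h^2,\Theta)$. We write $\equiv$ for equality modulo constant multiples of $g$.

\subsection{Second order integrability}
The next lemma recovers the second order results of \cite{BHMW,HSS}.

\begin{lemma}\label{Lcubic}
On $E_6/F_4$, $\cS_3$ vanishes on $\varepsilon(g)$. In Cases A and B, $h=\sigma_b$ is a critical point of $\cS_3$ if and only if $u^2$ and $v^2$ are multiples of the identity.
\end{lemma}
\begin{proof}
The first claim holds because $\mathfrak e_6$ has no invariant cubic polynomial. In general, Lemma \ref{AL2} and \eqref{basic} give
\begin{align*}
\cS_3(h)=\tfrac\Lambda{12}(3\kappa-2\tau)\fint\langle hb,b\rangle,\qquad 3\kappa-2\tau=\tfrac12\beta(n-1)+1\neq0.
\end{align*}
So in the classical cases $\cS_3$ is a nonzero multiple of $\fint\Tr b^3$. In Case A, Schur's lemma gives $\fint\Tr b^3=\frac18(\Tr u^3+\Tr v^3)$.

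In Case B it gives $\fint\Tr b^2=\frac d{N^2-1}\Tr u^2$, that is, $\fint\Tr(uv)=\frac1{N+1}\Tr u^2$. We polarize this identity and apply it to $u$ and the trace-free part of $u^2$. The result is
\begin{align*}
\fint\Tr b^3=\tfrac14\Tr u^3+\tfrac34\fint\Tr(u^2v)=\frac{N+4}{4(N+1)}\Tr u^3,
\end{align*}
and $N+4\neq0$. The gradient of $\Tr u^3$ is a multiple of the trace-free part of $u^2$.
\end{proof}

\section{Deformations of the classical spaces}

Throughout this section $u^2=x$ and $v^2=y$ are scalars, and $r=\frac12(x+y)$. In Case B we scale $h$ so that $x=y=1$.

\subsection{The quadratic tensors}
The contractions of $u\otimes u$ and $v\otimes v$ that we need are the quadratic forms
\begin{align*}
Z=\tfrac12\Tr(uXuX+vXvX),\qquad F_0=\tfrac12\big((\Tr uX)^2+(\Tr vX)^2\big).
\end{align*}
The contractions of the mixed tensor $u\otimes v$ are
\begin{align*}
U_1=\Tr(uXvX),\qquad U_2=\Tr((u\circ v)X^2),\qquad F_1=\Tr(uX)\Tr(vX),\qquad \phi=\Tr(uv).
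\end{align*}
In Case B we have $F_0=F_1$. We also put
\begin{align*}
\cH=U_1-U_2,\qquad P=U_2-\frac\phi N,\qquad Z_\pm=Z\pm F_0\mp\frac r{N\pm1}.
\end{align*}

\begin{lemma}\label{Ltensors}
We have $p=\frac12(Nr+\phi)$, $\nabla^2\phi=8\cH$, $W=-\frac\Lambda4P$, $E=\cH-Z+r$, and
\begin{align*}
h^2&=\tfrac14(Z+U_1+U_2+r)-\tfrac1{2N}(F_0+F_1),\\
B&=\tfrac\gamma2(F_1-F_0)+\tfrac\epsilon2(Z-U_1)+\tfrac14(\gamma N+6\epsilon)(r-U_2)+\tfrac\gamma4(Nr-\phi)-\tfrac1NE.
\end{align*}
\end{lemma}
\begin{proof}
Let $c=\frac12(u-v)$, so that $DX=i[c,X]$ by \eqref{uv}. Then $b^2=\frac12(r+u\circ v)$ and $c^2=\frac12(r-u\circ v)$. Moreover $\Tr(bXbX)=\frac12(Z+U_1)$ and $\Tr(cXcX)=\frac12(Z-U_1)$. This gives $p$ and $S=\frac12P$, as well as
\begin{align*}
E=-\Tr[c,X]^2=\cH-Z+r,\qquad \cJ=-\Tr[b,X]^2=-\cH-Z+r.
\end{align*}
The formulas for $\nabla^2\phi$ and $W$ now follow from \eqref{basic}. The one for $h^2$ follows from $|hX|^2=\Tr(b\circ X)^2-\frac1N(\Tr bX)^2$.

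For $B$, put $z_l=i[c,e_l]$ and $z^l=i[c,e^l]$. Then
\begin{align*}
B(X,X)=\tfrac12\sum\Tr(X^2z_lz^l+Xz_lXz^l)-\tfrac1NE(X,X).
\end{align*}
In Case B we have $c^\top=-c$. So in both cases \eqref{fierz} gives, for $Y\in J$,
\begin{align*}
\sum z_lYz^l=\gamma\big(\Tr(c^2Y)+\Tr(Y)c^2-2\Tr(cY)c\big)+\epsilon(c^2Y+Yc^2+2cYc).
\end{align*}
Apply this with $Y=1$ and $Y=X$, and use $(\Tr cX)^2=\frac12(F_0-F_1)$.
\end{proof}

\begin{lemma}\label{Leigen}
In Case A, $\cL Z_\pm=(4n\pm8)Z_\pm$, and $\cL=4n$ on $U_1$, $U_2$, $F_1$ and $\phi$. In Case B, $\cL Z_-=(2N-4)Z_-$, and $\cL=2N+4$ on $Z_+$, $\cH$, $P$ and $\phi_0=\phi-\frac N{N+1}$.
\end{lemma}
\begin{proof}
Consider Case B. If a tensor field $T(u,u)$ depends bilinearly and equivariantly on $u$, the Casimir description of $\Delta_L$ gives
\begin{align*}
\Delta_LT(u,u)=4NT(u,u)+2\sum T([Y_a,u],[Y^a,u]).
\end{align*}
By \eqref{fierz0} and $u^2=1$,
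\begin{gather*}
\sum\Tr([Y_a,u]X[Y^a,u]X)=2F_0,\qquad \sum\Tr([Y_a,u]X)\Tr([Y^a,u]X)=2(Z-1),\\
\sum[Y_a,u]\,Y\,[Y^a,u]^\top=2(uYv-Y)\quad\text{for }Y\in J.
\end{gather*}
Hence $\Delta_LZ=4NZ+4F_0$ and $\Delta_LF_0=4NF_0+4(Z-1)$. Likewise $\Delta_LU_j=(4N+4)U_j-4$ and $\Delta_L\phi=(4N+4)\phi-4N$. The claim follows since $\Lambda=N$.

In Case A we have $\Lambda=2n$, and the Casimir operator of each factor of $G$ is $2\sum\ad Y_a\ad Y^a$. Thus $\Delta_LZ=8nZ+8F_0$ and $\Delta_LF_0=8nF_0+8(Z-r)$. The two factors act separately on $u\otimes v$, so $\Delta_L=8n$ on its contractions.
\end{proof}

To compute pointwise inner products, regard our quadratic forms as compressions to $J_0$ of self-adjoint operators on $J$. For two such operators,
\begin{align}\label{inner}
\langle T,T'\rangle=\tr_J(TT')-\tfrac2N\Tr\big(T(1)T'(1)\big)+\tfrac1{N^2}\Tr T(1)\Tr T'(1).
\end{align}
By \eqref{fierz}, a term $X\mapsto YXY'$ contributes $\gamma\Tr Y\Tr Y'+\epsilon\Tr(Y^\top Y')$ to $\tr_J$. When $x=y=1$, words of odd length in $u$ and $v$ have zero trace. In that case we abbreviate
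\begin{align*}
\psi=N+\Tr(uvuv)=2\Tr(u\circ v)^2,\qquad \chi=\frac{\phi^2}{N^2}-\frac\psi N.
\end{align*}

\subsection{The group $SU(n)$}

\begin{theorem}\label{TA}
In Case A, $h$ is integrable up to second order and
\begin{align*}
Q(h)=\frac{n^3}{64}\Big(x^2+y^2-\frac{n^2-4}{2(n^2-1)}\,xy\Big).
\end{align*}
\end{theorem}
\begin{proof}
Put $T=\phi-F_1$. Lemma \ref{Ltensors} gives $E\equiv\cH-\frac12(Z_++Z_-)$ and $B\equiv-\frac12T-\frac n4P-\frac14(Z_+-Z_-)-\frac1nE$. With \eqref{E2} and Lemma \ref{Leigen} we obtain
\begin{align*}
h^2&\equiv\tfrac14\cH+\tfrac12P+\tfrac1{2n}T+\sum_\pm\tfrac{n\mp2}{8n}Z_\pm,\\
\Theta&\equiv\tfrac{12}n\cH+4nP+6T+3\kappa(Z_++Z_-),\\
\cE_2&=-\tfrac\kappa2\cH-\tfrac n4P+\sum_\pm\tfrac{(n\mp2)(n\pm1)}{4n}Z_\pm.
\end{align*}
So Proposition \ref{PQ} applies.

\emph{The tensors $Z_\pm$.} If $u^2=1$, the forms $Z_u=\Tr(uXuX)$ and $F_u=(\Tr uX)^2$ satisfy
\begin{align*}
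\tr Z_u=-1,\quad \tr F_u=n,\quad |Z_u|^2=n^2-1,\quad \langle Z_u,F_u\rangle=n,\quad |F_u|^2=n^2.
\end{align*}
Thus $Z_\pm$ is trace-free. Its parts coming from $u$ and from $v$ lie in inequivalent $G$-modules, so they are orthogonal. Therefore
\begin{align*}
(Z_\pm,Z_\pm)=\frac{n^2(n\pm2)}{2(n\pm1)}(x^2+y^2).
\end{align*}
The contribution of $Z_\pm$ to $(\widehat\cE_2,\cL^{-1}\cE_2)$ is $\frac1{128}(n\mp2)^2(n\pm1)(x^2+y^2)$. The two contributions add up to $\frac{n^3}{64}(x^2+y^2)$.

\emph{The mixed tensors.} Their inner products are proportional to $xy$, so let $x=y=1$. Then $\tr U_1=-\phi/n$, $\tr P=0$, $\tr F_1=\phi$, and \eqref{inner} gives
\begin{gather*}
|U_1|^2=\tfrac12(n^2+\phi^2)+\chi,\qquad \langle U_1,U_2\rangle=\chi,\qquad |U_2|^2=\tfrac n4\psi+\tfrac12\phi^2+\chi,\\
\langle F_1,U_1\rangle=n,\qquad \langle F_1,U_2\rangle=\tfrac12\psi,\qquad |F_1|^2=\tfrac12(n^2+\phi^2).
\end{gather*}
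By Schur's lemma, $\fint\phi^2=\frac{n^2}{n^2-1}$ and $\fint\psi=\frac{n(n^2-2)}{n^2-1}$. In units of $\frac{xy}{n^2-1}$, the Gram matrix is
\begin{align*}
\begin{array}{c|ccc}
&\cH&P&T\\\hline
\cH&\frac34n^4&-\frac14n^2(n^2-4)&-\frac32n^3\\[2pt]
P&&\frac14(n^2-4)^2&-\frac12n(n^2-4)\\[2pt]
T&&&\frac32n^2(n^2-2)
\end{array}
\end{align*}
We have $(\widehat\cE_2,\cH)=0$ because $\cH$ is a Hessian, and the table gives $(\widehat\cE_2,P)=(\cE_2,P)=0$. So the mixed tensors do not contribute to the second term of \eqref{Q}.

Finally, $\fint|h|^2=\frac14(n^2-4)r$. The mixed tensors, the tensors $Z_\pm$ and the constants \eqref{const2} contribute, in this order,
\begin{align*}
(h^2,\Theta)=\frac{n(n^2-4)}{n^2-1}\Big(\frac{n^2-6}4xy+\frac{3(n^2-4)}{16}(x^2+y^2)-\frac{3(n^2-4)}{16}(x+y)^2\Big)=-\frac{n^3(n^2-4)}{8(n^2-1)}xy.
\end{align*}
Now use \eqref{Q}.
\end{proof}

\subsection{The spaces $SU(n)/SO(n)$ and $SU(2n)/Sp(n)$}
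In Case B, $N\geq4$ or $N\leq-6$, since $u^2=1$ and $\Tr u=0$ force $m$ to be even.

\begin{lemma}\label{Lgram}
The tensors $P$ and $Z_-$ are trace-free, $\tr Z_+=\phi_0$, and $\tr\cH=-\frac{N+1}2\phi_0$. Moreover $(Z_-,Z_-)=\frac{N(N^2-4)}{2(N-1)}$. In units of $\omega=\frac{2N(N+2)}{(N+1)^2(N+3)}$, the remaining inner products are
\begin{align*}
\begin{array}{c|cccc}
&\cH&P&Z_+&\phi_0\\\hline
\cH&\frac{(N+1)(N+2)(3N+4)}{16}&-\frac{\kappa(N+1)(N+2)}4&\frac{(N+1)(N+2)}4&-\frac{(N+1)(N+2)}2\\[3pt]
P&&\kappa^2(N+1)&\kappa(N+1)&0\\[3pt]
Z_+&&&\frac{(N+1)(N+2)(N+3)}4-1&N+2\\[3pt]
\phi_0&&&&\frac{(N-1)(N+2)^2}2
\end{array}
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{fierz} and \eqref{inner}, pointwise,
\begin{gather*}
\tr Z=\tfrac\phi2-1,\qquad \tr F_0=\tfrac{N+\phi}2,\qquad \tr U_1=\tfrac N2-\tfrac\phi N,\qquad \tr U_2=\tfrac dN\phi,\\
|U_1|^2=\tfrac14(N^2+\phi^2+\psi)+\chi,\qquad \langle U_1,U_2\rangle=\tfrac\phi2+\chi,\qquad |U_2|^2=\tfrac{N+2}8\psi+\tfrac14\phi^2+\chi,\\
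\langle F_0,U_1\rangle=\tfrac{N+\phi}2,\qquad \langle F_0,U_2\rangle=\langle F_0,Z\rangle=\tfrac\psi4+\tfrac\phi2,\qquad |F_0|^2=\tfrac14(N+\phi)^2.
\end{gather*}
It remains to find three mean values. By Lemma \ref{Leigen}, $\phi_0$ is an eigenfunction with eigenvalue $4N+4$, so $\fint\phi=\frac N{N+1}$. Let $V=\fint\phi_0^2$. Since $|\nabla\phi|^2=16E(b,b)=8(2N-\psi)$, we get $\fint\psi=2N-\frac{N+1}2V$. The pointwise values now give
\begin{align*}
(\cH,\cH)=\frac{N^2(N+2)^2}{2(N+1)^2}-\frac{N^2+5N-4}{16}V.
\end{align*}
On the other hand, Bochner's formula for $\phi_0$ reads $64(\cH,\cH)=(4N+4)(3N+4)V$. Comparing the two expressions gives $V=(N+2)\omega$.

The entries involving only $\cH$, $P$ and $\phi_0$ follow by substitution. For the others, note that $F_0\equiv\frac12(Z_+-Z_-)$. By orthogonality of the eigenspaces, $(Z_+,T)=2(F_0,T)$ for $T=\cH,P,Z_+,\phi_0$, and $(Z_-,Z_-)=-2(F_0,Z_-)$.
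\end{proof}

\begin{theorem}\label{TB}
In Case B, $h$ is integrable up to second order. For the positive definite metric $\nu\Tr(XY)$,
\begin{align*}
Q(h)=\frac{m(m+4\nu)^2(3m+4\nu)}{512(m+3\nu)}.
\end{align*}
\end{theorem}
\begin{proof}
Lemma \ref{Ltensors} gives $E\equiv\cH-\frac12(Z_++Z_-)$ and $B\equiv-\frac{N+4}{4N}(E+\phi_0)-\frac{N+8}8P$. With \eqref{E2} and Lemma \ref{Leigen} we obtain
\begin{align*}
8Nh^2&\equiv2N\cH+4NP+(N-4)Z_++4\phi_0+(N+4)Z_-,\\
\Theta&\equiv\tfrac{12}N\cH+(2N+6)P+\tfrac{3(N-4)(N+2)}{4N}Z_++\tfrac{3(N+2)}N\phi_0+3\kappa Z_-,\\
8N\cE_2&=-(N^2+4N-8)\cH-N(N+4)P+(N^2+N-4)Z_+-4\phi_0+(N+4)(N-1)Z_-.
\end{align*}
So Proposition \ref{PQ} applies. By Lemma \ref{Lgram}, $\tr\cE_2=\frac\kappa4(N+1)\phi_0$, and the inner products of $8N\widehat\cE_2$ with $\cH,P,Z_+,\phi_0$ are
\begin{align*}
N(N+1)\kappa\omega\,\Big(0,\ \ N+1,\ \ N^2+N-3,\ \ -\tfrac12(N-2)(N+2)(N+3)\Big).
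\end{align*}
Hence the eigenspace $\cL=2N+4$ contributes
\begin{align*}
\frac{N(N+1)^2(N+3)(N^2-N-4)\kappa\omega}{64N^2(2N+4)}=\frac{(N-2)(N+4)(N^2-N-4)}{256N}
\end{align*}
to the second term of \eqref{Q}. The tensor $Z_-$ contributes $\frac{(N+4)^2(N-1)(N+2)}{256N}$. Together,
\begin{align*}
(\widehat\cE_2,\cL^{-1}\cE_2)=\frac{N(N+1)(N+4)}{128}.
\end{align*}

Next, the inner products of $h^2$ with $\cH,P,Z_+,\phi_0$ are
\begin{align*}
\frac{\kappa\omega}{16}\Big((N+1)(N+2),\ \ \frac{(N+1)(N^2+4N-24)}N,\ \ 2(N^2+6N+1),\ \ 8(N+2)\Big).
\end{align*}
Also $\fint|h|^2=\frac{\kappa N(N+2)}{2(N+1)}$. The eigenspace $\cL=2N+4$, the tensor $Z_-$ and the constants \eqref{const2} contribute, in this order,
\begin{align*}
(h^2,\Theta)&=\frac{\kappa\omega}{32N}(7N^4+44N^3-5N^2-222N-72)+\frac{3\kappa^2N(N+2)}{4(N-1)}-\frac{3\kappa^2N^3(N+2)}{(N-1)(N+1)^2}\\
&=-\frac{N(N^2-4)(N+4)}{32(N+3)}.
\end{align*}
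For the metric $\Tr(XY)$, formula \eqref{Q} therefore gives
\begin{align*}
Q(h)=\frac{N(N+4)}{512}\Big(4(N+1)-\frac{N^2-4}{N+3}\Big)=\frac{N(N+4)^2(3N+4)}{512(N+3)}.
\end{align*}
It remains to put $N=\nu m$ and multiply by $\nu$.
\end{proof}

\section{Deformations of $E_6/F_4$}

Here $d=26$, $\Lambda=24$ and $\kappa=\frac73$. Let $b$ be any nonzero Killing field, scaled so that $\fint p=1$. Put $F=b\otimes b$ and $p_0=p-1$.

\begin{lemma}\label{LE}
The following identities hold:
\begin{gather*}
h^2=-\tfrac12S+\tfrac1{12}p+\tfrac16F,\qquad \cJ=6S+p-2F,\qquad B=3-p+\tfrac16E,\qquad \tr E=12(3-p),\\
\cL p_0=24p_0,\qquad \cL S=24S,\qquad \cL F=56F-24S-4p-\nabla^2p,\\
|S|^2=\tfrac7{18}p^2,\qquad \langle S,F\rangle=\tfrac16p^2,\qquad \langle S,E\rangle=0,\qquad \fint p^2=\tfrac{21}{20},\qquad \fint\langle F,E\rangle=\tfrac9{10}.
\end{gather*}
\end{lemma}
\begin{proof}
The Cayley--Hamilton identity in $J$ says that $\sigma_X\sigma_XX=\frac16|X|^2X$ for $X\in J_0$. Its polarization is
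\begin{align}\label{CH}
\sigma_X^2=-\tfrac12\sigma_{\sigma_XX}+\tfrac1{12}|X|^2+\tfrac16X\otimes X.
\end{align}
This gives $h^2$. We also get $|\sigma_bb|^2=\frac16p^2$, which gives $|S|^2$ and $\langle S,F\rangle$. By the diagonalization in Lemma \ref{Ljordan}, $\cJ=4(L_{b\circ b}-L_b^2)=4(S+\frac13p-h^2-\frac13F)$. This gives $\cJ$.

The $F_4$-module $S^2\mathfrak f_4$ has irreducible summands of dimensions $1$, $324$ and $1053$ \cite{Sl}, so it does not contain $J_0$. Hence
\begin{align}\label{zero}
\sum_l\sigma_{De_l}De_l=0.
\end{align}
Consequently $\langle S,E\rangle=0$, and \eqref{CH} gives $B=\frac1{12}\tr E+\frac16E$.

Since $\mathfrak f_4$ is simple, the invariant norm of $b$ as an element of $\mathfrak e_6$ has square $p+c\tr E$ at every point, for a constant $c$. By Schur's lemma the mean values of the two terms are in the ratio $26:52$. As $\fint\tr E=\Lambda\fint p=24$, we get $p+\frac1{12}\tr E=3$. Therefore $\nabla^*\nabla p=2\Lambda p-2\tr E=72p_0$.

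By \eqref{zero}, $\nabla^*\nabla(\sigma_bb)=2\Lambda\sigma_bb$, so $\Delta_LS=72S$. Next, $\Delta_LF=4\Lambda F-2E-2\cJ$, and $E=\cJ+\frac12\nabla^2p$. This gives $\cL F$.

The only invariant quartic polynomials on $\mathfrak e_6$ are the multiples of the fourth power of the norm. So $\fint p^2$ equals the mean of the fourth power of the length of the $J_0$-component over the sphere of radius $\sqrt3$ in $\mathbb R^{78}$. This mean is $9\cdot\frac{26\cdot28}{78\cdot80}=\frac{21}{20}$. Finally, $\fint\langle F,E\rangle=\frac14\fint|\nabla p|^2=18\fint p_0^2=\frac9{10}$.
\end{proof}

\begin{theorem}\label{TE}
On $E_6/F_4$, $h=\sigma_b$ is integrable up to second order and $Q(h)=\frac{27}8$.
\end{theorem}
\begin{proof}
By Lemma \ref{LE},
\begin{align*}
F=\tfrac1{26}+F'+F'',\qquad F'=\tfrac1{32}\nabla^2p+\tfrac34S+\tfrac18p_0,
\end{align*}
where $\cL F'=24F'$, $\cL F''=56F''$ and $\tr F''=0$. Since $\langle F,\cJ\rangle=0$ and $\langle S,\cJ\rangle=2p^2$, we have $(F,\nabla^2p)=\frac95$ and $(S,\nabla^2p)=-\frac{21}5$. Also $(S,S)=\frac{49}{120}$ and $(S,F)=\frac7{40}$. Hence
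\begin{align*}
(F',F')=(F,F')=\tfrac{31}{160},\qquad (F'',F'')=\tfrac{21}{20}-\tfrac1{26}-\tfrac{31}{160}=\tfrac{1701}{2080}.
\end{align*}
Substituting Lemma \ref{LE} and $W=-12S$ into \eqref{E2}, we find
\begin{align*}
\cE_2=\tfrac{13}3F-\tfrac56\nabla^2p-22S-\tfrac53p+\tfrac32=-\tfrac{67}{96}\nabla^2p-\tfrac{75}4S-\tfrac98p_0+\tfrac{13}3F''.
\end{align*}
So Proposition \ref{PQ} applies. We have $\tr\cE_2=21p_0$, and
\begin{align*}
(\widehat\cE_2,\nabla^2p)=0,\qquad (\widehat\cE_2,S)=-\tfrac{189}{40},\qquad (\widehat\cE_2,p_0)=-\tfrac{63}5.
\end{align*}
It follows that
\begin{align*}
(\widehat\cE_2,\cL^{-1}\cE_2)=\tfrac1{24}\Big(\tfrac{75}4\cdot\tfrac{189}{40}+\tfrac98\cdot\tfrac{63}5\Big)+\tfrac1{56}\cdot\tfrac{169}9\cdot\tfrac{1701}{2080}=\tfrac{5481}{1280}+\tfrac{351}{1280}=\tfrac{729}{160}.
\end{align*}

For the other term, $\Theta=72h^2-8E-6(3-p)-12S$. Pointwise, $|h^2|^2=\frac{11}{36}p^2$, $\langle h^2,S\rangle=-\frac16p^2$ and $\langle h^2,E\rangle=p(3-p)+\frac16\langle F,E\rangle$. Thus
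\begin{align*}
(h^2,\Theta)=\fint\Big(24p^2-22p(3-p)-\tfrac43\langle F,E\rangle\Big)=-\tfrac{189}{10}.
\end{align*}
By \eqref{Q}, $Q(h)=\frac{729}{160}-\frac{189}{160}=\frac{27}8$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
By Lemma \ref{Lcubic}, Theorems \ref{TA}, \ref{TB} and \ref{TE} cover every nonzero critical point $h$ of $\cS_3$ on $\varepsilon(g)$. They show that $h$ is integrable up to second order with $Q(h)>0$. Every deformation that is integrable up to second order is such a critical point, so this proves the first claim of Theorem \ref{T2}. If $h$ were integrable up to third order, then $\frac d{ds}\cS(g_s)=O(s^4)$ along the corresponding curve, and so $Q(h)=0$. This proves Theorem \ref{T2}.

Proposition \ref{Pcrit} now applies to the spaces \eqref{list}. For the other spaces in Theorem \ref{T1}, $\varepsilon(g)=0$ on the universal cover by \cite{Ko80}, and rigidity follows as usual. On a quotient, we move a nearby Einstein metric into the slice and lift it to the universal cover. Proposition \ref{Pcrit} shows that the lift is the symmetric metric.
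\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We first show that $2\Lambda$ is not an eigenvalue of the Laplacian on functions. The restricted root system is $A_{n-1}$ with multiplicity $\beta$. By the Cartan--Helgason theorem, the eigenvalues are the Casimir values of the sums of fundamental spherical weights. The $k$-th fundamental weight gives
\begin{align*}
2\Lambda\,\frac{k(n-k)(\beta n+2)}{\beta n^2}.
\end{align*}
For $n\geq3$ this is larger than $\Lambda$ and different from $2\Lambda$. The Casimir value is superadditive on dominant weights, so every sum of two or more fundamental weights gives an eigenvalue larger than $2\Lambda$.

The rest of the argument is standard (compare \cite{PS,Kr}). Suppose that $\Rc(g_j)+\nabla^2f_j=\Lambda_jg_j$ with $g_j\to g$. Taking the trace shows that $\Lambda_j\to\Lambda$ and $\nabla f_j\to0$. After adding a constant, $f_j$ satisfies $\Delta f_j-|\nabla f_j|^2+2\Lambda_jf_j=0$. If infinitely many $f_j$ were nonzero, a subsequence of $f_j/\|f_j\|_{L^2}$ would converge to an eigenfunction of $g$ with eigenvalue $2\Lambda$. So $g_j$ is Einstein for large $j$, and Theorem \ref{T1} applies.
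\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By Theorem \ref{TE} there is a curve with $\cE(g_s)=O(s^3)$ and $\cS(g_s)=\cS(g)+\frac{27}8s^4+O(s^5)$. By the Lichnerowicz--Obata theorem, $\frac{d\Lambda}{d-1}$ is not an eigenvalue of the Laplacian. So the implicit function theorem gives a conformal factor $1+O(s^3)$ which changes $g_s$ into a metric $\tilde g_s$ of constant scalar curvature $d\Lambda$. This changes $\cS$ by $O(s^6)$. Since $\cS(\tilde g_s)=2\Lambda\Vol(\tilde g_s)/\Vol(g)$ and $\cS(g)=2\Lambda$, we get $\Vol(\tilde g_s)>\Vol(g)$ for small $s\neq0$.
\end{proof}

\appendix
\section{Variation formulas}
In this appendix $g$ is Einstein, $h$ is a trace-free Killing tensor with $\nabla^*\nabla h=\Lambda h$ and $\cL h=0$, and $g'=ge^{sh}$. Let $C$ be the difference of the Levi-Civita connections of $g'$ and $g$. Since $dV_{g'}=dV_g$, we have $C^k_{kl}=0$ and
\begin{align}\label{ric}
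\Rc(g')_{ij}=\Lambda g_{ij}+\nabla_kC^k_{ij}-C^k_{il}C^l_{kj}.
\end{align}

\begin{lemma}\label{AL1}
We have $\cE(g')=s^2\cE_2+O(s^3)$, where $\cE_2$ is given by \eqref{E2}.
\end{lemma}
\begin{proof}
The linear term is $\frac s2\cL h=0$. Put $\Gamma_{kij}(T)=\frac12(\nabla_iT_{jk}+\nabla_jT_{ik}-\nabla_kT_{ij})$. The Killing equation gives $\Gamma_{kij}(h)=-\nabla_kh_{ij}$, so
\begin{align*}
C^k_{ij}=-s\nabla_kh_{ij}+s^2\big(\tfrac12\Gamma_{kij}(h^2)+h_{kl}\nabla_lh_{ij}\big)+O(s^3).
\end{align*}
For every symmetric $T$, commuting derivatives gives $2\nabla_k\Gamma_{kij}(T)=\Delta_LT_{ij}+\nabla_i(\divg T)_j+\nabla_j(\divg T)_i$. Contracting the Killing equation with $h$ gives $\divg(h^2)=-\frac14d|h|^2$. Squaring it gives $\nabla_kh_{il}\nabla_lh_{kj}=\frac12A_{ij}-B_{ij}$. Substitute these into \eqref{ric} and subtract $\Lambda g'$.
\end{proof}

\begin{lemma}\label{AL2}
We have $\cS(g')=\cS(g)-s^3\big(h,\frac\Lambda6h^2+\frac12W\big)+\frac{s^4}{16}(h^2,\Theta)+O(s^5)$.
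\end{lemma}
\begin{proof}
Take the trace of \eqref{ric} with respect to $g'$ and integrate by parts. This shows that $\cS(g')=\fint I-(d-2)\Lambda$, where
\begin{align*}
I=\Lambda\tr e^{-sh}+\tfrac14g'^{ij}\nabla_ig'^{kl}\nabla_jg'_{kl}+\tfrac12g'_{jl}\nabla_ig'^{kl}\nabla_kg'^{ij}.
\end{align*}
At a point choose an orthonormal eigenbasis of $h$, with eigenvalues $\eta_i$. Let $\varsigma_{kl}$ be the value of $\sinh(z)/z$ at $z=\frac s2(\eta_k-\eta_l)$. The derivative of the matrix exponential is
\begin{align*}
\nabla_i(e^{\pm sh})_{kl}=\pm s\,e^{\pm s(\eta_k+\eta_l)/2}\varsigma_{kl}\nabla_ih_{kl}.
\end{align*}
Write $[\Psi]=\sum_{i,k,l}\Psi(\eta_i,\eta_k,\eta_l)(\nabla_ih_{kl})^2$ and $w_{ikl}=e^{-s(\eta_i+\eta_k)/2}\varsigma_{kl}\varsigma_{il}$. By the Killing equation,
\begin{align*}
2\nabla_ih_{kl}\nabla_kh_{il}=(\nabla_lh_{ik})^2-(\nabla_ih_{kl})^2-(\nabla_kh_{il})^2.
\end{align*}
Therefore
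\begin{align*}
I=\Lambda\sum_ie^{-s\eta_i}+s^2\big[-\tfrac14e^{-s\eta_i}\varsigma_{kl}^2+\tfrac14w_{kli}-\tfrac12w_{ikl}\big].
\end{align*}
The coefficient of $s$ in $I$ is zero, and that of $s^2$ is $\frac\Lambda2|h|^2-\frac12|\nabla h|^2$, which has mean zero. Using $\varsigma_{kl}=1+\frac{s^2}{24}(\eta_k-\eta_l)^2+O(s^4)$ and the symmetry in $k$ and $l$, we find that the next two coefficients are
\begin{align*}
I_3=-\tfrac\Lambda6\tr h^3+\tfrac12[\eta_i],\qquad
I_4=\tfrac\Lambda{24}\tr h^4-\tfrac3{16}[\eta_i^2]-\tfrac1{12}[\eta_k^2]-\tfrac18[\eta_i\eta_k]+\tfrac7{48}[\eta_k\eta_l].
\end{align*}
Here $[\eta_i^2]=\langle h^2,A\rangle$ and $[\eta_k^2]=\langle h^2,B\rangle$. The functions $h_{ij}\nabla_i\nabla_j\tr h^2$, $h_{ij}\nabla_i\nabla_j\tr h^3$ and $\Delta\tr h^4$ have mean zero. This gives, respectively,
\begin{align*}
\fint[\eta_i]=-(h,W),\qquad \fint[\eta_i\eta_k]=-\tfrac12(h^2,W),\qquad \fint[\eta_k\eta_l]=(h^2,\Lambda h^2-2B).
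\end{align*}
Substituting these into $I_3$ and $I_4$ proves the lemma.
\end{proof}

\end{document}
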